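\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{coro}[theorem]{Corollary}
\newtheorem{OpenProblem}[theorem]{Open Problem}
\numberwithin{equation}{section}

\newcommand{\pr}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\G}{\mathbb{G}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf{1}}
\newcommand{\wt}{\mathsf{w}}
\newcommand{\Ps}{\mathsf{P}_*}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\cut}{cut}
\DeclareMathOperator{\MC}{MC}
\DeclareMathOperator{\Sens}{Sens}
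\DeclareMathOperator{\avg}{avg}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title{\Large On the Max-Cut of Random Graphs:\\
Polynomial Time Beats Polynomials of Nearly Linear Degree}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study how closely an algorithm can approach the maximum cut of the random graph $\G(n,p)$. When $d=np(1-p)$ is large, the maximum cut exceeds half the number of edges by a surplus of order $n\sqrt d$. We show that every algorithm of average sensitivity $D\le n^{1-\delta}$, and in particular every normalized polynomial of degree $D$, loses at least a $1/\mathrm{polylog}(D)$ fraction of this surplus, provided $d\ge\mathrm{polylog}(D)$. We also give a polynomial time algorithm which loses only a $d^{-a}$ fraction, for an absolute constant $a>0$.

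Consequently a cut of $\G(n,1/2)$ within $n^{3/2}/\mathrm{polylog}(n)$ of the maximum can be found in polynomial time, while polynomials of degree $n^{1-\delta}$ find one with vanishing probability. The low-degree heuristic would predict nearly exponential running time for this task.

The lower bound does not come from a gap in the overlaps of pairs of solutions. We show instead that the conditional expectations of a nearly optimal algorithm obey an ultrametric inequality with polynomially small error. Doubling the noise in the input can then move the output only by a small additive amount, so very many doublings are needed before the output decorrelates.
\end{abstract}

\section{Introduction and Main Results}

\subsection{Context and previous results}

Max-Cut on a random graph is a standard test case for average case optimization. For the graph with $n$ nodes and $cn$ edges, Coppersmith, Gamarnik, Hajiaghayi and Sorkin~\cite{CGHS} showed that the maximum cut is $(c/2+\Theta(\sqrt c))n$. Gamarnik and Li~\cite{GL} confined the coefficient of $\sqrt c$ to $[0.47523,0.55909]$. They asked for its exact value, and whether the optimum can be reached by a local algorithm, that is, by a factor of i.i.d. Dembo, Montanari and Sen~\cite{DMS} identified the coefficient as $\Ps/\sqrt2$, where $\Ps=0.763\ldots$ is the ground state energy of the Sherrington--Kirkpatrick (SK) model.

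The algorithmic question is also understood to leading order in the degree. Following Subag's work on spherical models~\cite{Subag}, Montanari~\cite{Montanari} gave a message passing algorithm which reaches any fixed fraction of $\Ps$, and El Alaoui, Montanari and Sellke~\cite{AMS,AMSlocal} obtained a local version for locally tree-like regular graphs of large degree. These results assumed that the Parisi measure has no gap in its support. This has now been proved, by Lopatto~\cite{Lopatto} at positive temperature and by H.-B.~Chen~\cite{Chen} at zero temperature (see also~\cite{OpenAI}). For Gaussian couplings, Herman, Chakrabarti, Kim and Ozgul~\cite{HCKO} recently obtained polynomially small error in polynomial time, given an oracle for the Parisi solution.

The question about local algorithms is part of a broader one: on a random optimization problem, are stable algorithms as powerful as all efficient algorithms? Most of the evidence for hardness in this area consists of lower bounds for stable algorithms, proved through the overlap gap property~\cite{GS,Gamarnik}. The classes ruled out in this way include local algorithms~\cite{GS,CGPR}, Lipschitz algorithms~\cite{HSlip}, and low-degree polynomials and shallow circuits~\cite{GJW,HSstrong}. The low-degree heuristic reads the failure of degree $D$ as evidence that time roughly $e^{D}$ is needed; see the discussions in~\cite{HSstrong,Sellke}.

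Some exceptions are known. Gaussian elimination solves XOR-SAT. The shortest path problem has the overlap gap property, although polynomials of logarithmic degree solve it~\cite{LS}. For hypothesis testing, several forms of the low-degree conjecture have been refuted~\cite{HW,BHJK,JV,Mao}. To our knowledge, no separation between polynomial time and low degree was known for Max-Cut or for the optimization of a mean field spin glass.

\subsection{Our contribution}

We prove such a separation for Max-Cut, and it extends to nearly linear degree.

Throughout, $G\sim\G(n,p)$ with $p\le1/2$, and $d=np(1-p)$. For $x,y\in\R^n$ we use the normalized quantities $\ip xy=\frac1n\sum_ix_iy_i$ and $|x|=\ip xx^{1/2}$. An \emph{algorithm} is any map $A$ from graphs on $n$ nodes to $[-1,1]^n$, possibly depending on an independent random seed. An output $x$ is scored by
\[
\cut_G(x)=\sum_{ij\in E(G)}\frac{1-x_ix_j}2,
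\]
the expected size of the cut obtained by rounding the coordinates independently to $\pm1$. The largest possible score is the Max-Cut value $\MC(G)$. The \emph{sensitivity} of $A$ is
\[
\Sens(A)=\frac12\sum_e\E\,|A(G)-A(G^{(e)})|^2 ,
\]
where $e$ ranges over pairs of nodes, $G^{(e)}$ is $G$ with the pair $e$ resampled, and both runs use the same seed. This is the total influence of an average output coordinate.

\begin{theorem}\label{thm:hard}
There is an absolute constant $K$ with the following property. Let $\delta\in(0,1)$, $n\ge n_0(\delta)$ and $2\le D\le n^{1-\delta}$. Put $\eps=(K\log D)^{-K}$ and suppose $d\ge\eps^{-K}$. Then every algorithm $A$ with $\Sens(A)\le D$ satisfies
\[
\pr\Big(\cut_G(A(G))\ge\MC(G)-\eps n\sqrt d\Big)\le D^{-\delta/4}.
\]
\end{theorem}

Thus accuracy $\eps$ costs sensitivity exponential in a power of $1/\eps$, until the sensitivity becomes nearly linear in $n$. The running time behaves differently.

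\begin{theorem}\label{thm:alg}
There are absolute constants $a,d_0>0$ and a randomized algorithm, running in time polynomial in $n$, with the following property. If $d\ge d_0$, then with probability $1-O(n^{-10})$ it returns a bisection $\sigma$ with
\[
\cut_G(\sigma)\ge\MC(G)-n\,d^{1/2-a}.
\]
With the same probability, $\MC(G)=\frac12|E(G)|+\frac12n\sqrt d\,\big(\Ps+O(d^{-a})\big)$.
\end{theorem}

Unlike~\cite{HCKO}, this theorem applies to graphs at every large degree and needs no oracle. Its exponent is much worse than theirs. Together the two theorems give the separation.

\begin{coro}\label{cor:sep}
Let $d\ge(\log n)^{K'}$ for a large absolute constant $K'$; for example, let $p=1/2$. Consider the task of finding a cut within $n\sqrt d/(\log n)^{K+1}$ of the maximum. A polynomial time algorithm solves it with probability tending to one. For every fixed $\delta>0$, the following solve it with probability tending to zero:
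\begin{enumerate}
\item[(i)] polynomial maps $f$ of degree at most $n^{1-\delta}$ in the edge indicators, with $\E|f|^2\le n^{\delta/2}$, whose coordinates are clipped to $[-1,1]$;
\item[(ii)] for $p=1/2$, circuits of polynomial size and depth $(1-\delta)\log n/\log\log n$, made of NOT gates and AND and OR gates of unbounded fan-in.
\end{enumerate}
\end{coro}

In the sparse setting of~\cite{GL} we obtain a lower bound on the radius of a factor of i.i.d.

\begin{coro}\label{cor:local}
There is $c>0$ such that the following holds for every large fixed $d$ and all large $n$. A local algorithm of radius at most $d^c$ achieves the accuracy of Theorem~\ref{thm:alg} with probability at most $\exp(-d^c)$.
\end{coro}

The separation concerns accuracy which vanishes slowly. It does not contradict the belief that stable algorithms are optimal at fixed accuracy. The range of $D$ in Theorem~\ref{thm:hard} is essentially the best possible, as Proposition~\ref{prop:sharp} shows.

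We now describe the proof of Theorem~\ref{thm:hard}. Resample the edges in continuous time, and let $q(s)$ be the expected overlap of the outputs at times $0$ and $s$. Sensitivity $D$ forces $q(s)\approx q(0)$ for $s\ll1/D$. Chaos in disorder forces $q(s)\approx0$ for constant $s$. Our main estimate is that an algorithm of accuracy $\eps$ satisfies
\begin{equation}\label{eq:intro}
q(b)-q(2b)\le C(\eps+b)^c .
\end{equation}
Summing over the $O(\log D)$ dyadic scales in between gives $\eps^c\log D\gtrsim1$.

To see the origin of~\eqref{eq:intro}, let $x$ be the present output and $x'$ the expected output after a further time $b$. The left side of~\eqref{eq:intro} equals $\E\ip{x-x'}{x'}$. If $x$ and $x'$ were nodes of a tree with orthogonal increments, as in Parisi's picture, this inner product could not be positive. That a violation of ultrametricity should cost energy was predicted by Franz, Parisi and Virasoro~\cite{FPV}. We prove the version we need by following the two martingales which end at $x$ and $x'$. When they are at different radii, any correlation between their increments causes a loss in the generalized TAP potential of Chen, Panchenko and Subag~\cite{CPS}. The bound on a single step uses uniform concentration over many orthogonal directions, an idea of Subag which was applied to algorithmic lower bounds in~\cite{HSmulti}; see also~\cite{HSS}.

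This argument needs the increments to be spread over many directions. Low sensitivity does not guarantee that, since the output may for instance flip its global sign at random times. We therefore forbid a sparse set of transitions of the resampling chain, chosen by an energy decrement argument, and prove~\eqref{eq:intro} for the restricted chain. The construction is a dynamical analogue of the pinning lemma~\cite{Pinning}.

The algorithm of Theorem~\ref{thm:alg} is a Gaussian walk, related to the Hessian ascent of~\cite{Subag} and of Jekel, Sandhu and Shi~\cite{JSS}. We take from~\cite{JSS} the idea of building a covariance matrix from a resolvent. As in Bansal's discrepancy algorithm~\cite{Bansal}, the covariance actually used at each step is found by semidefinite programming.

Section~\ref{sec:prelim} collects the facts we need about the SK model and transfers them to graphs. Theorem~\ref{thm:alg} is proved in Section~\ref{sec:upper}, Theorem~\ref{thm:hard} in Section~\ref{sec:lower}, and the corollaries in Section~\ref{sec:cor}. We end with some open problems.

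\section{Preliminary results. The Parisi solution, universality and the TAP potential}\label{sec:prelim}

The letters $c,C$ denote positive absolute constants which may change from line to line. They never depend on $K$ or $\delta$. Similarly, $\Lambda_t$ denotes a quantity of the form $(2/(1-t))^C$. We assume that $d$, and hence $n$, exceeds a large constant. An event holds \emph{with overwhelming probability} (w.o.p.) if it fails with probability $O(n^{-10})$. We write $\avg_i$ for an average over the index $i$, and $\|\cdot\|_F$ for the Frobenius norm.

Let $J$ be the symmetric matrix with zero diagonal and $J_{ij}=(p-\one_{ij\in E(G)})/\sqrt d$. Put $H(x)=H_G(x)=\frac12\ip x{Jx}$. Then
\begin{equation}\label{eq:cut}
\cut_G(x)=\frac{|E(G)|}2+\frac{n\sqrt d}2H(x)-\frac p4\big(n^2\ip x\one^2-n|x|^2\big).
\end{equation}

\subsection{The Parisi solution}

For a nonnegative, nondecreasing, integrable function $\gamma$ on $[0,1)$, let $\Phi$ solve
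\begin{equation}\label{eq:pde}
\Phi_t+\tfrac12\big(\Phi_{hh}+\gamma(t)\Phi_h^2\big)=0,\qquad\Phi(1,h)=|h|.
\end{equation}
By~\cite{AC}, $\Ps$ is the minimum of $\Phi(0,0)-\frac12\int_0^1t\gamma(t)\,dt$. From now on $\gamma$ is the minimizer. Let $B_t$ be a Brownian motion and let $dX_t=\gamma(t)\Phi_h(t,X_t)\,dt+dB_t$ with $X_0=0$.

\begin{theorem}[{\cite[Theorem 1.3 and Section 3.1]{Chen}}]\label{thm:chen}
The function $\gamma$ is smooth on $[0,1)$, and $\E\,\Phi_h(t,X_t)^2=t$ for all $t<1$. For $t<1$ the function $\Phi(t,\cdot)$ is even, $\Phi_{hh}>0$, $\Phi_h(t,\cdot)$ maps $\R$ onto $(-1,1)$, and $\Phi_{hhh}\le0$ for $h>0$. Each $h$-derivative of $\Phi$ is continuous and bounded on $[0,t]\times\R$.
\end{theorem}

Define $\Psi(t,x)=\sup_h(xh-\Phi(t,h))$ for $|x|\le1$. For $|x|<1$ define $u(t,x)=\Phi_{hh}(t,h)$, where $\Phi_h(t,h)=x$. The function $\Psi$ is bounded, is even and convex in $x$, and tends to zero uniformly as $t\to1$. By~\eqref{eq:pde},
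\begin{equation}\label{eq:psi}
\Psi_t=\tfrac12(u+\gamma x^2),\qquad\Psi_{xx}=1/u .
\end{equation}
Put $M_t=\Phi_h(t,X_t)$, $U_t=\Phi_{hh}(t,X_t)$ and $\chi(t)=\E U_t$. It\^o's formula gives $dM=U\,dB$ and $dU=-\gamma U^2dt+\Phi_{hhh}\,dB$. It also gives $\frac d{dt}\E\Psi(t,M_t)=\chi(t)+t\gamma(t)/2$. We obtain the identities used in~\cite{AMS}:
\begin{equation}\label{eq:ident}
\E U_t^2=1,\qquad\chi(t)=1-\int_0^t\gamma,\qquad\Ps=\int_0^1\chi .
\end{equation}

\begin{lemma}\label{lem:reg}
(a) On $[0,t]$, the function $\gamma$ and the first four $h$-derivatives of $\Phi$ are bounded by $\Lambda_t$, and $u^2$ is $\Lambda_t$-Lipschitz in both variables.

(b) For $0\le t'\le t<1$ we have $\chi(t')-\chi(t)\ge c(t-t')^2$.
\end{lemma}

\begin{proof}
(a) Since $\chi\ge0$ we have $\int_0^1\gamma\le1$, so $\gamma(t)\le1/(1-t)$. Let $\rho=(1-t)/2$. On $[t,t+\rho^2]$, rescale time by $\rho^2$ and space by $\rho$. Then $\Phi_h$ becomes a solution, bounded by one, of a backward viscous Burgers equation on a unit time interval with coefficient $\rho\gamma\in[0,1]$. Duhamel's formula bounds its spatial derivatives at the left endpoint by absolute constants. Hence $|\partial_h^k\Phi(t,\cdot)|\le C\rho^{1-k}$ for $1\le k\le4$. Finally $\partial_x(u^2)=2\Phi_{hhh}$ and $\partial_t(u^2)=2(\Phi_{hh}\Phi_{thh}-\Phi_{hhh}\Phi_{th})$, and~\eqref{eq:pde} bounds the time derivatives.

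(b) The function $f=-\Phi_{hhh}$ solves $f_t+\frac12f_{hh}+\gamma\Phi_hf_h+3\gamma\Phi_{hh}f=0$. It vanishes at $h=0$ and is nonnegative for $h>0$. It is not identically zero at time $1/2$, because $\Phi_{hh}$ is positive and integrable. The strong maximum principle and Hopf's lemma give $f_h(0,0)>0$. As $X_t=B_t+O(t)$, we get $\E f(t,X_t)^2\ge ct$ for small $t$. Differentiating $\E U_t^2=1$ gives $2\gamma(t)\E U_t^3=\E f(t,X_t)^2$. So $\gamma(t)\ge ct$ for small $t$, and by monotonicity for all $t$. Now use~\eqref{eq:ident}.
\end{proof}

\subsection{Comparison with Gaussian couplings}

The \emph{free chain} $(G^s)_{s\ge0}$ starts at $G$ and resamples every pair of nodes at rate one. Let $J^s$ be the matrix of $G^s$. Let $\tilde J,\tilde J^s$ be GOE matrices with off-diagonal variance $1/n$ and correlation $e^{-s}$, and put $\tilde H(x)=\frac12\ip x{\tilde Jx}$. Then $\E\tilde H(x)\tilde H(y)=\ip xy^2/(2n)$. The next lemma is the usual Lindeberg comparison~\cite{Chat1}.

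\begin{lemma}\label{lem:univ}
Let $k\ge1$, and consider a family of at most $e^{kn}$ functions of the form
\[
f(J,J')=b_0+\frac1n\sum_{i\le j}(b_{ij}J_{ij}+b'_{ij}J'_{ij}),\qquad|b_{ij}|,|b'_{ij}|\le8 .
\]
For each $s$, w.o.p.\ $\max_ff(J,J^s)\le\E\max_ff(\tilde J,\tilde J^s)+Ckd^{-1/6}$.
\end{lemma}

\begin{proof}
Let $\beta=d^{1/6}$. The function $(\beta n)^{-1}\log\sum_fe^{\beta nf}$ is within $k/\beta$ of the maximum, and its third derivatives are $O(\beta^2/n)$. Off the diagonal, the entries of the two ensembles have the same first and second moments, and third absolute moments $O(1/(n\sqrt d))$. Replacing them one pair at a time changes the expectation by $O(\beta^2/\sqrt d)$. Adding the Gaussian diagonal can only increase the expected maximum. Finally, the edge exposure martingale of $\max_ff(J,J^s)$ has increments $O(1/(n\sqrt d))$ and total conditional variance $O(1/n)$. By Freedman's inequality, a deviation of $d^{-1/6}$ has probability at most $\exp(-cn^{2/3})$.
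\end{proof}

W.o.p.\ we have
\begin{equation}\label{eq:edges}
|E(G)|\le n^2p,\qquad\text{and hence}\qquad\|J\|_F^2\le6n,\quad\frac1n\sum_{i,j}|J_{ij}|\le6\sqrt d .
\end{equation}
A \emph{grid point} is a vector with coordinates in $\lceil d\rceil^{-1}\Z$. The cube contains at most $e^{Cn\log d}$ grid points. By~\eqref{eq:edges}, rounding toward zero to a grid point changes $H$ by $O(d^{-1/2})$. Put $\zeta=d^{-1/7}$.

\begin{lemma}\label{lem:basic}
For each $s>0$, the following hold w.o.p., simultaneously for all $x,y\in[-1,1]^n$.
\begin{enumerate}
\item[(a)] $|H(x)-H(y)|\le2|x-y|\,|x+y|+\zeta$.
\item[(b)] $|H_G(x)-H_{G^s}(x)|\le3\sqrt s+\zeta$.
\item[(c)] If $d\ge d_0(s)$ and $\ip xy\ge1/100$, then $H_G(x)+H_{G^s}(y)\le2\Ps-\theta(s)$. Here $\theta(s)>0$ depends only on $s$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (a) and (b), apply Lemma~\ref{lem:univ} to grid points and use the standard bounds on $\|\tilde J\|_{\rm op}$.

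For (c) we use chaos in disorder at zero temperature, due to Chen, Handschy and Lerman~\cite[Section 1.4 and the proof of Theorem 2]{CHL}. For two SK Hamiltonians with correlation $e^{-s}$, they show that restricting the pair $\sigma,\sigma'\in\{\pm1\}^n$ to $|\ip\sigma{\sigma'}|\ge1/200$ lowers the maximal total energy per spin by a positive constant, except with probability exponentially small in $n$. Lemma~\ref{lem:univ} transfers this to $(G,G^s)$. For $x,y$ in the cube, independent rounding preserves the expected energies, and keeps the overlap above $1/200$ except with probability $e^{-cn}$.
\end{proof}

\subsection{The TAP potential}

For $x\in(-1,1)^n$ and $t=|x|^2$ define
\[
F(x)=F_G(x)=H(x)-\avg_i\Psi(t,x_i)-\frac12\int_t^1s\gamma(s)\,ds,\qquad\bar u(x)=\avg_iu(t,x_i).
\]
This is the functional of~\cite{CPS} with the order parameter held fixed at $\gamma$. It satisfies
\begin{equation}\label{eq:FH}
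F(x)\ge H(x).
\end{equation}
Indeed, for $s\in[t,1]$ put $r=(s-t)/(1-t)$ and consider $(1-r)\avg_i\Psi(s,x_i)+r\Psi(s,1)$. This function of $s$ vanishes at $s=1$. Since $\Psi(s,1)\ge\Psi(s,x_i)$, equation~\eqref{eq:psi} shows that it grows at rate at least $\frac12\gamma(s)((1-r)t+r)=\frac12s\gamma(s)$.

For small $\eps>0$ let $\cK=[-1+\eps,1-\eps]^n$. On $\cK$ we have $\Lambda_t\le\eps^{-C}$, and $|\Psi_x|\le C/\eps$ by convexity.

\begin{lemma}\label{lem:guerra}
W.o.p.\ $H\le\Ps+\zeta$ on $[-1,1]^n$. If $d\ge\eps^{-C}$, then w.o.p.\ every $x\in\cK$ satisfies, with $t=|x|^2$,
\[
F(x)\le\Ps+\zeta-\Lambda_t^{-1}\big(\bar u(x)-\chi(t)\big)^4 .
\]
\end{lemma}

\begin{proof}
We use Guerra's interpolation bound~\cite{Guerra} for general spins~\cite{Panchenko}, at zero temperature. If $S\subset[-1,1]^n$ is a finite set on which $|x|^2=t$, and $\psi$ is bounded, then
\begin{equation}\label{eq:guerra}
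\E\max_{x\in S}\big(\tilde H(x)-\avg_i\psi(x_i)\big)\le\Phi^\psi(0,0)-\frac12\int_0^ts\gamma(s)\,ds .
\end{equation}
Here $\Phi^\psi$ solves the equation in~\eqref{eq:pde} on $[0,t]$ with terminal value $\sup_x(xh-\psi(x))$. This is the limit $\beta\to\infty$ of the bound at inverse temperature $\beta$ with order parameter $\gamma/\beta$. It has no error term because $|x|^2$ is constant on $S$. The case $S=\{\pm1\}^n$, $\psi=0$, together with Lemma~\ref{lem:univ} and the multilinearity of $H$, gives the first claim.

Now take $\psi=\Psi(t,\cdot)-\lambda u(t,\cdot)$ with $|\lambda|\le1$. By Lemma~\ref{lem:reg}, $\Psi_{xx}\ge1/\Lambda_t$ and $u$ is $\frac12$-H\"older with constant $\Lambda_t$. So the terminal value is at most $\Phi(t,h)+\lambda\Phi_{hh}(t,h)+\Lambda_t|\lambda|^{4/3}$. Let $\Phi+e$ be the solution with terminal value $\Phi+\lambda\Phi_{hh}$. Then
\[
e_s+\tfrac12e_{hh}+\gamma\Phi_he_h+\tfrac12\gamma e_h^2=0,
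\]
so $\exp(\gamma_1e(s,X_s))$ is a submartingale for $\gamma_1=\gamma(t)+1$. By Hoeffding's lemma, $e(0,0)\le\gamma_1^{-1}\log\E\exp(\gamma_1\lambda U_t)\le\lambda\chi(t)+\Lambda_t\lambda^2$. By~\eqref{eq:guerra} and the comparison principle, in the Gaussian model the expected maximum over $S$ of
\[
F(x)+\lambda\big(\bar u(x)-\chi(t)\big)-\Lambda_t|\lambda|^{4/3}
\]
is at most $\Ps$.

Let $x$ range over the grid points of $\cK$ and $\lambda$ over multiples of $1/\lceil d\rceil$. The pair $(t,\lambda)$ takes polynomially many values, so by Gaussian concentration the expected overall maximum is at most $\Ps+C\sqrt{\log n/n}$. Apply Lemma~\ref{lem:univ}. Rounding $x$ and $\lambda$ costs at most $\eps^{-C}d^{-1/2}$. Optimizing over $\lambda$ finishes the proof.
\end{proof}

\section{Upper bound. A semidefinite random walk}\label{sec:upper}

In this section we prove Theorem~\ref{thm:alg}. Let $\kappa=1/\lceil d^{a_0}\rceil$, where the constant $a_0>0$ is so small that every factor $\kappa^{-C}$ below is at most $d^{1/100}$. By Lemma~\ref{lem:reg} we can fix an integer $w_*\le\kappa^{-C}$ which bounds $U_t$ for $t\le1-\kappa$. A \emph{speed} is an element of $\kappa\Z\cap[\kappa,w_*]$. A \emph{correlation matrix} is a positive semidefinite matrix with unit diagonal.

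\begin{proposition}\label{prop:sdp}
There is $L=\kappa^{-C}$ such that the following holds w.o.p. For every vector of speeds $w=(w_1,\dots,w_n)$ there is a correlation matrix $\Sigma$ with $\|\Sigma\|_{\rm op}\le L$ and
\begin{equation}\label{eq:sdp}
\frac1{2n}\sum_{i,j}J_{ij}w_iw_j\Sigma_{ij}\ge\ip w\one\,|w|-\kappa .
\end{equation}
\end{proposition}

We first derive the theorem from this proposition.

\begin{proof}[Proof of Theorem~\ref{thm:alg}]
\emph{A scalar chain.} Let $\Delta$ be a large integer power of $\kappa$ and let $k_*=(1-\kappa)/\Delta$. Consider a controlled chain on $\Delta\Z$ started at $x_0=0$. At step $k<k_*$ we choose a speed $w_k$, draw a standard normal $z$, and put $\hat z=z\one_{|z|\le1/\kappa}$. We then let $x_{k+1}$ be an unbiased random rounding of $x_k+\sqrt\Delta\,w_k\hat z$ to an adjacent point of $\Delta\Z$. The chain has at most $\kappa^{-C}$ reachable states. We maximize
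\[
\sum_{k<k_*}\Delta\,\E w_k\quad\text{subject to}\quad\E w_k^2\ge1-\kappa\ \text{ for all }k,\qquad\E\dist(x_{k_*},[-1,1])^2\le9\kappa^2 .
\]
This is a linear program of size $\kappa^{-C}$ in the laws of the pairs $(x_k,w_k)$. Any solution is realized by a \emph{policy} which draws $w_k$ from its conditional law given $x_k$.

The value of the program is at least $\Ps-\kappa$. To see this, take for $\sqrt\Delta\,z$ the increments of the Brownian motion $B$, and let $w_k$ be $U_{k\Delta}$ rounded up to a speed. By~\eqref{eq:ident}, $\E w_k^2\ge1$ and the objective is at least $\int_0^{1-\kappa}\chi\ge\Ps-\kappa$. Since $dM=U\,dB$, the $L^2$ distance from $x_{k_*}$ to $M_{1-\kappa}\in[-1,1]$ is at most $\kappa+\kappa^{-C}(\sqrt\Delta+e^{-c/\kappa^2})\le2\kappa$. The constraints hold with slack, so here and below it suffices to compute with $n$ bits of precision.

\emph{The walk.} Fix a graph satisfying~\eqref{eq:edges}, Lemma~\ref{lem:basic}(a), Proposition~\ref{prop:sdp} and $H\le\Ps+\zeta$. From now on $x_k$ and $w_k$ are vectors, and $x_0=0$. At step $k$ each node independently draws its speed from the optimal policy. We find a matrix $\Sigma$ as in Proposition~\ref{prop:sdp} by semidefinite programming and draw $z\sim N(0,\Sigma)$. Node $i$ then makes one step of the scalar chain using $z_i$, with independent rounding.

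Since $\Sigma_{ii}=1$, each coordinate follows the scalar chain exactly, even conditionally on the past of all coordinates. Moreover, for $|f|\le1$,
\begin{equation}\label{eq:var}
\Var\big(\avg_if(x_{k,i},w_{k,i})\big)\le Ck_*L/n ,
\end{equation}
and the same holds for functions of $x_{k_*,i}$. Indeed, each increment of the Doob martingale of this average is an average of bounded functions, either of independent coins or of the variables $z_i$. In the second case its variance is $O(L/n)$ by the Hermite expansion, because the Schur powers of $\Sigma$ have operator norm at most $L$.

The Hermite expansion also gives $|\E\hat z_i\hat z_j-\Sigma_{ij}|\le e^{-c/\kappa^2}|\Sigma_{ij}|$. The steps are centered, $J$ has zero diagonal, and $\|J\|_F\|\Sigma\|_F\le Cn\sqrt L$. Hence, by~\eqref{eq:sdp} and then~\eqref{eq:var},
\[
\E H(x_{k+1})-\E H(x_k)\ge\Delta\big(\E\ip{w_k}\one|w_k|-2\kappa\big)\ge\Delta\big((1-\kappa)\E\ip{w_k}\one-3\kappa\big).
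\]
Summing over $k$ gives $\E H(x_{k_*})\ge\Ps-C\kappa$.

\emph{Rounding.} Clip $x_{k_*}$ to the cube. By Lemma~\ref{lem:basic}(a), applied after dividing by the range $\kappa^{-C}$ of the chain, this costs $O(\kappa)$ in expected energy. Round the coordinates independently to $\pm1$, which costs nothing. By~\eqref{eq:var} the expected fraction of signs that must be flipped to get a bisection $\sigma$ is $O(\kappa)$, and flipping them costs $O(\sqrt\kappa)$. Thus $\E H(\sigma)\ge\Ps-C\sqrt\kappa$.

As $H\le\Ps+\zeta$, Markov's inequality gives $H(\sigma)\ge\Ps-C\sqrt\kappa$ with probability at least $1/2$. We return the best of $n$ independent runs. Both claims now follow from~\eqref{eq:cut} with $a=a_0/3$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:sdp}]
Fix $w$. The maximum of the left side of~\eqref{eq:sdp} over the admissible $\Sigma$ is a convex function of the edge indicators, with Lipschitz constant at most $w_*^2\sqrt{L/(nd)}$. By Talagrand's convex concentration inequality, it falls $\kappa/2$ below its mean with probability at most $C\exp(-\kappa^Cnd)$. This allows a union bound over $w$. So it suffices to construct a matrix $\Sigma$ which satisfies~\eqref{eq:sdp} in expectation, with $\kappa/2$ in place of $\kappa$.

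Let $\rho$ be a large power of $\kappa$ and let $v=\sqrt{1-\rho}\,w/|w|$, so that $\rho\le v_j^2\le1/\rho$. Put
\[
g_j=\Big(\sqrt{v_j^{-2}-\rho^2}-\mathrm i\rho\Big)^{-1},\qquad\bar g=\avg_jg_j,\qquad\Theta_j=\re(g_j^{-1}+\bar g).
\]
Then $|g_j|=v_j$, $\im g_j=\rho v_j^2$, $\re g_j\ge(1-\rho)v_j$, and $g_j^{-1}=\Theta_j-\mathrm i\rho^2-\bar g$. Let
\[
R=\big(\mathrm{diag}(\Theta)-\mathrm i\rho^2-J\big)^{-1},\qquad\bar R=\tfrac1n\tr R,\qquad g'_j=(\Theta_j-\mathrm i\rho^2-\bar R)^{-1}.
\]
Both $\|R\|_{\rm op}$ and $|g'_j|$ are at most $\rho^{-2}$.

In the Schur complement formula for $1/R_{jj}$, the quadratic form has conditional variance $O(\rho^{-4}/d)$. Its conditional mean is within $O(\rho^{-2}/n)$ of $\bar R$. Hence $\E|R_{jj}-g_j'|^2\le\rho^{-C}/d$. Put $e=\avg_j|R_{jj}-g'_j|$. Taking imaginary parts gives $(\im\bar R+\rho^2)\avg_j|g_j'|^2\le\im\bar R+e$. So if $e\le\rho^2$, then $\avg_j|g'_j|^2\le1$ and
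\[
|\bar R-\bar g|\le e+|\bar R-\bar g|\avg_j|g_jg'_j|\le e+\sqrt{1-\rho}\,|\bar R-\bar g| .
\]
If $e>\rho^2$ we use $|\bar R-\bar g|\le2\rho^{-2}$. In both cases $|\bar R-\bar g|\le2\rho^{-4}e$. Therefore $\E|R_{jj}-g_j|^2\le\rho^{-C}/d$.

The real matrix $Y=\rho^{-1}\im R$ satisfies $0\preceq Y\preceq\rho^{-3}I$. We have $\frac1n\tr JR=\avg_j(\Theta_j-\mathrm i\rho^2)R_{jj}-1$, and replacing $R_{jj}$ by $g_j$ turns the right side into $\bar g^2$. Thus, up to errors of $L^2$ norm $\rho^{-C}d^{-1/2}$,
\[
Y_{jj}=v_j^2,\qquad\frac1{2n}\tr JY=(1-\rho)\re\bar g\ge(1-\rho)^2\ip v\one .
\]
Let $S$ be diagonal with $S_{jj}=\min(1,v_j/\sqrt{Y_{jj}})$. Add a nonnegative diagonal matrix to $SYS$ to obtain $Y'$ with $Y'_{jj}=v_j^2$. Then $|\tr J(Y'-Y)|\le2\rho^{-3}\|J\|_F\|I-S\|_F$, which has mean at most $n\rho^{-C}d^{-1/2}$. The correlation matrix $\Sigma_{jk}=Y'_{jk}/(v_jv_k)$ has norm at most $L=2\rho^{-4}$. For this matrix the left side of~\eqref{eq:sdp} has mean at least
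\[
(1-\rho)^{3/2}\ip w\one|w|-\rho^{-C}d^{-1/2}\ge\ip w\one|w|-\kappa/2 .\qedhere
\]
\end{proof}

\section{Lower bound. The restricted resampling chain}\label{sec:lower}

In this section we prove Theorem~\ref{thm:hard}. Fix $\delta,D,\eps,d$ as in its statement, and set
\[
\alpha=D^{-\delta/4},\qquad\ell=\eps^{C_0},\qquad m=\lceil\ell^{-5}\log d\rceil,\qquad\omega=n^{-\delta/100}.
\]
The absolute constant $C_0$ is chosen large enough for Lemma~\ref{lem:step}, and $K$ is chosen large after $C_0$. Then $\eps$ is smaller than any prescribed constant, $\zeta$ and $d^{-a}$ are at most $\eps$, and $m\le d^{1/100}$. Also $m$ is at most a fixed power of $\log n$. Hence any fixed power of $m$, times any fixed positive power of $\omega$, tends to zero as $n\to\infty$.

Call a graph \emph{good} if it satisfies~\eqref{eq:edges}, Lemmas~\ref{lem:basic}(a) and~\ref{lem:guerra}, the estimate for $\MC(G)$ in Theorem~\ref{thm:alg}, and Lemma~\ref{lem:step} below. The graph $G$ is good w.o.p.

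Suppose for a contradiction that $A$ succeeds with probability greater than $\alpha$. For some value of the seed, the success probability minus $\alpha\Sens(A)/(2D)$ is at least $\alpha/2$. Fix this value. Then $A$ is deterministic, succeeds with probability at least $\alpha/2$, and has sensitivity at most $2D/\alpha$. Replace $A$ by $(1-\eps)A$, which takes values in $\cK$. By~\eqref{eq:cut}, with probability at least $\alpha/3$ the graph is good and $H_G(A(G))\ge\Ps-C\eps$.

A \emph{move} is an unordered pair $\{G,G'\}$ of graphs which differ in one edge. Its \emph{flux} is $\pr(G)$ times the rate at which the free chain jumps from $G$ to $G'$; this is symmetric in $G,G'$. We write $\nabla f$ for the change of a function $f$ along a move. The total flux is at most $nd/2$, and $\Sens(A)$ is the sum of $|\nabla A|^2$ weighted by flux.

We first isolate a set of successful graphs with small boundary. Let
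\[
e(G)=\max_{y\in[-1,1]^n}\big(H_G(y)-4|y-A(G)|\big).
\]
On good graphs $0\le e(G)-H_G(A(G))\le\zeta$, and on every move $|\nabla e|\le4|\nabla A|+1/(n\sqrt d)$. Average over levels in an interval of length $\eps$ just below $\Ps-C\eps$. By Cauchy--Schwarz, some level is crossed by $e$ along moves of total flux at most $C\eps^{-1}\sqrt{ndD/\alpha}$. Let $\Omega$ be the set of good graphs on which $e$ is at least this level. Then $\pr(\Omega)\ge\alpha/3$ and
\begin{equation}\label{eq:success}
H_G(A(G))\ge\Ps-C\eps\qquad\text{for all }G\in\Omega .
\end{equation}
Let $\mu=\pr(\,\cdot\mid\Omega)$. Define the \emph{weight} $\wt$ of a move as its flux divided by $\pr(\Omega)$. The total weight is at most $2nd/\alpha$, and $\sum\wt|\nabla A|^2\le D_1:=6D/\alpha^2$. Put $B=\sqrt{2ndD_1/\alpha}$. For large $n$,
\begin{equation}\label{eq:B}
D_1\le n,\qquad D_1\le B\le4n^{1-\delta/8}\sqrt d .
\end{equation}
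The moves which touch a bad graph have flux $O(n^{-8})$. So the moves which leave $\Omega$ have total weight at most $CB/\eps$.

Given a set $\cM$ of moves inside $\Omega$, the \emph{restricted chain} $(G_s)$ starts from $\mu$ and runs like the free chain, except that it rejects every move outside $\cM$. It is stationary and reversible. Denote its filtration by $\cF_s$, its semigroup by $P_s=e^{-s\cL}$, and its Dirichlet form by $\cE_\cM(f)=\sum_\cM\wt|\nabla f|^2$. Write $\|f\|^2=\E_\mu|f|^2$.

\begin{proposition}\label{prop:chain}
The set $\cM$ can be chosen so that the following hold, with $\omega_1=\omega^{1/11}$.
\begin{enumerate}
\item[(a)] The moves which touch $\Omega$ and are not in $\cM$ have total weight at most $n^{1-\delta/20}\sqrt d$.
\item[(b)] For $T\le1$, let $x_s=\E[A(G_T)\mid\cF_s]$. The expected number of jumps of $x_s$ with squared length greater than $\ell$ is at most $\omega_1/\ell^2$.
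\item[(c)] Let $0=\tau_0\le\tau_1\le\dots\le\tau_\nu$ be stopping times, where $\nu$ is a stopping index of finite mean. Let $\Pi_j$ be an $\cF_{\tau_j}$-measurable orthogonal projection of rank at most $r$. Then the martingale in (b) satisfies
\[
\E\sum_{j<\nu}\big|\Pi_j(x_{\tau_{j+1}}-x_{\tau_j})\big|^2\le\omega_1r(1+\E\nu).
\]
\end{enumerate}
\end{proposition}

Fix such a set $\cM$. Run the restricted chain $G_s$ and the free chain $G^s$ from the same graph $G_0\sim\mu$, with the same clocks and the same resampled values. They can disagree on a pair of nodes only if its last update was rejected. Each disagreement changes $H$ by at most $1/(n\sqrt d)$. So for $s\le1$, part (a) gives
\begin{equation}\label{eq:couple}
\E\sup_x|H_{G_s}(x)-H_{G^s}(x)|\le2n^{-\delta/20},\qquad
\E\sup_x|H_{G_s}(x)-H_{G_0}(x)|\le C(\sqrt s+\eps),
\end{equation}
where $x$ ranges over the cube. The second bound follows from the first and Lemma~\ref{lem:basic}(b), because $\mu\le n\pr$ and $|H|\le n$.

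\begin{proposition}\label{prop:ultra}
Let $q(s)=\E\ip{A(G_0)}{A(G_s)}$. For $0<b\le1/4$,
\[
q(b)-q(2b)\le C(\eps^c+b^c).
\]
\end{proposition}

The two propositions imply the theorem as follows.

\begin{proof}[Proof of Theorem~\ref{thm:hard}]
By Lemma~\ref{lem:basic}(a) we have $H(x)\le2|x|^2+\zeta$. Since $\Ps>1/2$, \eqref{eq:success} gives $q(0)\ge1/4$. Also $q(0)-q(b)\le bD_1$. Choose an absolute constant $b_0\le1/4$ with $\sum_{k\ge1}C(2^{-k}b_0)^c\le1/20$. Apply Proposition~\ref{prop:ultra} with $b=2^{-k}b_0$ for $1\le k\le\lceil\log_2(20D_1)\rceil$. For $K$ large this gives
\[
q(b_0)\ge\frac14-\frac1{20}-\frac1{20}-C\eps^c\log D\ge\frac1{10}.
\]
On the other hand, by~\eqref{eq:success} and~\eqref{eq:couple}, with probability $1-o(1)$ as $n\to\infty$,
\[
H_{G_0}(A(G_0))+H_{G^{b_0}}(A(G_{b_0}))\ge2\Ps-C\eps>2\Ps-\theta(b_0).
\]
Lemma~\ref{lem:basic}(c) then gives $q(b_0)\le1/100+o(1)$, a contradiction.
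\end{proof}

\subsection{Choosing the moves. Proof of Proposition~\ref{prop:chain}}

For $\lambda>0$ let
\[
R_\cM(\lambda)=\min_{f:\Omega\to\R^n}\Big(\|f-A\|^2+\lambda^{-1}\cE_\cM(f)\Big).
\]
The minimizer is $\phi_\lambda=\lambda(\lambda+\cL)^{-1}A$, and $R_\cM(\lambda)=\E_\mu\ip A{\cL(\lambda+\cL)^{-1}A}$. So $R_\cM(\lambda)$ lies in $[0,1]$ and is $\frac14$-Lipschitz in $\log\lambda$. It can only decrease when moves are deleted. Also $\cE_\cM(\phi_\lambda)\le\min(\lambda,D_1)$.

\emph{Step 1: the choice of $\cM$.} We will arrange that
\begin{equation}\label{eq:irred}
R_\cM(\lambda)-R_{\cM'}(\lambda)\le\omega+\frac{\omega^{3/2}}B\,\wt(\cM\setminus\cM')\qquad\text{for all }\cM'\subset\cM\text{ and }\lambda\ge1/n .
\end{equation}
Start with all moves inside $\Omega$. While~\eqref{eq:irred} fails for some $\cM'$ and $\lambda$, replace $\cM$ by $\cM'$. A failure requires $\lambda\le n^2$, because $R_\cM(\lambda)\le D_1/\lambda$. Each replacement deletes weight at most $B\omega^{-3/2}$. It also lowers $\int_{1/n}^{n^2}R_\cM(\lambda)\,d\lambda/\lambda$ by at least $\omega^2/2$. So the process stops after deleting weight at most $6B\omega^{-7/2}\log n$. With~\eqref{eq:B}, this proves (a). From now on we write $\cE=\cE_\cM$.

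\emph{Step 2: resolvent estimates.} For $k\ge1$ we consider two kinds of seminorms $N$ on functions $f:\Omega\to\R^n$.
\begin{enumerate}
\item[(I)] $N(f)^2=\sum_{\mathcal B}\wt|\nabla f|^2$, where $\mathcal B\subset\cM$ has weight at most $k$.
\item[(II)] $N(f)^2=\sum_\cM\wt\ip{\nabla f}{\overline W\nabla f}$. Here $W(G)$ is a positive semidefinite matrix of trace at most one, $\sum_\cM\wt\|\nabla W\|_F^2\le k$, and the bar denotes the average over the two ends of the move.
\end{enumerate}
In both cases $N^2\le\cE$. We claim that
\begin{equation}\label{eq:res}
N(\phi_\lambda)^2\le C\sqrt\omega\,(\lambda+k)\qquad\text{for all }\lambda>0 .
\end{equation}
If $\lambda<1/n$ or $\lambda>D_1/\omega$, this follows from $\cE(\phi_\lambda)\le\min(\lambda,D_1)$. Otherwise we use~\eqref{eq:irred}. Write $\phi=\phi_\lambda$.

In case (I), delete $\mathcal B$ and use $\phi$ as a test function. This gives $N(\phi)^2\le\omega\lambda+\omega^{3/2}\lambda k/B\le\sqrt\omega(\lambda+k)$.

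In case (II), let $\rho=\sqrt\omega$ and let $g$ be a standard normal vector in $\R^n$. Put $\xi(G)=n^{-1/2}g^{\mathsf T}\phi(G)+\xi_0$, where $\xi_0$ is independent and uniform on $[0,\rho]$. Obtain $\cM'$ by deleting the moves along which $\lfloor\xi/\rho\rfloor$ changes. Their expected weight is at most $\rho^{-1}\sum_\cM\wt|\nabla\phi|\le B/\rho$. So the right side of~\eqref{eq:irred} has mean at most $2\rho^2$.

Let $y=\xi-\rho\lfloor\xi/\rho\rfloor\in[0,\rho)$, and use the test function
\[
f=\phi-\rho\sqrt n\,y\,Wg .
\]
Since $\|W\|_F\le1$ we have $\E\|f-\phi\|^2\le\rho^4$, and so $\E\|f-A\|^2\le\|\phi-A\|^2+3\rho^2$. On $\cM'$ we have $\nabla y=\nabla\xi$, and therefore
\[
\nabla f=(I-\rho\overline Wgg^{\mathsf T})\nabla\phi-\rho\sqrt n\,\bar y\,(\nabla W)g .
\]
The first term has mean square at most $(1+3\rho^2)|\nabla\phi|^2-2\rho\ip{\nabla\phi}{\overline W\nabla\phi}$. The second has mean square at most $\rho^4\|\nabla W\|_F^2$. Sum the squared length of the right side over all of $\cM$, and use Cauchy--Schwarz and $\cE(\phi)\le\lambda$. We get
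\[
\E\,\cE_{\cM'}(f)\le\cE(\phi)-2\rho N(\phi)^2+C\rho^2(\lambda+k).
\]
Thus the left side of~\eqref{eq:irred} has mean at least $2\rho N(\phi)^2/\lambda-C\rho^2(1+k/\lambda)$. This proves~\eqref{eq:res}.

\emph{Step 3: from the resolvent to the semigroup.} Extend $N$ to complex functions as a Hermitian seminorm. The function $f_z=z(z+k)^{-1/2}(z+\cL)^{-1}A$ is holomorphic in the sector $|\arg z|\le5\pi/6$. By the spectral theorem $N(f_z)^2\le\cE(f_z)\le C$ there. By~\eqref{eq:res}, $N(f_z)\le C\omega^{1/4}$ for $z>0$. The three lines theorem in the variable $\log z$ gives $N(f_z)\le C\omega^{1/20}$ for $|\arg z|\le2\pi/3$.

Now write $P_sA=\frac1{2\pi\mathrm i}\int e^{sz}(z+\cL)^{-1}A\,dz$, where the contour consists of the rays $\arg z=\pm2\pi/3$, $|z|\ge1/s$, joined by the arc of radius $1/s$ through the positive axis. This yields
\begin{equation}\label{eq:semi}
N(P_sA)^2\le\min\big(n,\ C\omega^{1/10}(s^{-1}+k)\big),
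\end{equation}
where the first bound is $\cE(P_sA)\le D_1\le n$. If $N_s$ is a seminorm of either kind with parameter $k_s$, then splitting the integral at $s=n^{-2}$ gives
\begin{equation}\label{eq:int}
\int_0^TN_s(P_sA)^2ds\le C\omega^{1/10}\Big(\log n+\int_0^Tk_s\,ds\Big).
\end{equation}

\emph{Step 4: proof of (b).} We have $x_s=P_{T-s}A(G_s)$ for $s\le T$, and $x_s$ is constant afterwards. Let $\mathcal B_s$ be the set of moves in $\cM$ with $|\nabla P_sA|^2>\ell$. Its weight is at most $\cE(P_sA)/\ell$, and $\int_0^\infty\cE(P_sA)\,ds\le1/2$. The expected sum of the squared lengths of the jumps in (b) is twice the left side of~\eqref{eq:int} for the sets $\mathcal B_s$. It is therefore at most $\omega_1/\ell$, and (b) follows.

\emph{Step 5: proof of (c).} Let $\Pi(s)=\Pi_j$ on $[\tau_j,\tau_{j+1})$, and $\Pi(s)=0$ outside $[0,\tau_\nu)$. Put
\[
W_s(G)=r^{-1}\,\E[\Pi(s)\mid G_s=G].
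\]
By the martingale isometry, the left side of (c) equals $2r\int_0^TN_{W_s}(P_{T-s}A)^2ds$, where $N_W$ is the seminorm of kind (II) defined by $W$.

The strong Markov property and reversibility give $dW_s=-\cL W_s\,ds+\varsigma(ds)$. The source term records the jumps of $\Pi$:
\[
\varsigma(ds)(G)=\frac1{r\mu(G)}\,\E\sum_\tau\big(\Pi(\tau)-\Pi(\tau-)\big)\one_{\tau\in ds,\;G_\tau=G}.
\]
There are at most $1+\nu$ jumps, so $\sum_G\mu(G)\int\|\varsigma(ds)(G)\|_F\le2(1+\E\nu)$. Since $W_{0-}=0$ and $\|W_s(G)\|_F\le1$, the energy identity for $\E_\mu\|W_s\|_F^2$ gives
\[
\int_0^T\sum_\cM\wt\|\nabla W_s\|_F^2\,ds\le2(1+\E\nu).
\]
Now (c) follows from~\eqref{eq:int}.\qed

\subsection{Bounds on a single step}

The next lemma concerns the graph only and does not involve the algorithm. It says that, outside a subspace of low dimension, $F$ is almost concave at scale $\sqrt\ell$. It also gives a strict loss when two points with different values of $\bar u$ take correlated steps.

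Let $x,x'\in\cK$, $t=|x|^2$ and $t'=|x'|^2$. A \emph{step} is a pair $(v,v')$ with $x+v,\,x'+v'\in\cK$. It is \emph{short} if $|v|^2+|v'|^2\le9\ell$, and \emph{long} otherwise.

\begin{lemma}\label{lem:step}
W.o.p.\ the following holds for all $x,x'\in\cK$. There are a linear functional $\Xi$, bounded by $C/\eps$ on all steps, and an orthogonal projection $\Pi$ of rank at most $3m$ whose range contains $x$ and $x'$, such that every short step satisfies
\[
F(x+v)+F(x'+v')-F(x)-F(x')\le\Xi(v,v')-g(v,v')+\eps\ell+m^2\big(|\Pi v|+|\Pi v'|\big).
\]
Here
\[
g(v,v')=\Lambda_{t\vee t'}^{-1}\,\ell^{-3}\,\ip v{v'}^4\,\big(\bar u(x)-\bar u(x')\big)^4 .
\]
\end{lemma}

\begin{proof}
It is enough to treat grid points $x,x',v,v'$ with $|v|^2+|v'|^2\le10\ell$, with error $\eps\ell/2$ and rank at most $2m$. In general we round $x,x',x+v,x'+v'$ toward zero, and add $x,x'$ to the range of $\Pi$. By~\eqref{eq:edges} and Lemma~\ref{lem:reg}, this costs $O(m^2d^{-1/2})\le\eps\ell/2$. Write $\Lambda=\Lambda_{t\vee t'}$.

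\emph{Step 1: expansion.} Put $h_i=\Psi_x(t,x_i)$, and define
\[
b_i(y)=\Psi(t,x_i+y)-\Psi(t,x_i)-h_iy\ge0,\qquad\cR(v)=H(v)-\avg_ib_i(v_i)-\tfrac12\bar u(x)|v|^2 .
\]
Define $h'_i,b'_i,\cR'$ in the same way from $x'$. By~\eqref{eq:psi}, the derivative in $s$ of
\[
\avg_i\Psi(s,x_i+v_i)+\frac12\int_s^1r\gamma(r)\,dr
\]
is $\frac12\avg_iu(s,x_i+v_i)+\frac12\gamma(s)(|x+v|^2-s)$. For $s$ between $t$ and $|x+v|^2=t+|v|^2+2\ip xv$, this equals $\frac12\bar u(x)+O(\eps^{-C}\ell^{1/4})$ by Lemma~\ref{lem:reg}. Therefore
\begin{equation}\label{eq:expand}
F(x+v)-F(x)=\ip{Jx-h}v+\cR(v)+O\big(\eps^{-C}(|\ip xv|+\ell^{5/4})\big).
\end{equation}
Let $\Xi(v,v')=\ip{Jx-h}v+\ip{Jx'-h'}{v'}$. It is $O(1/\eps)$ on all steps, by Lemma~\ref{lem:basic}(a) and polarization.

\emph{Step 2: many orthogonal steps.} We claim that w.o.p.\ the following holds for all $x,x'$. Let $(v_j,v'_j)$, $1\le j\le m$, be steps as above, such that any two vectors with different indices have inner product at most $1/m$ in absolute value. Then
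\begin{equation}\label{eq:many}
\avg_j\big(\cR(v_j)+\cR'(v'_j)+g(v_j,v'_j)\big)\le\eps\ell/4 .
\end{equation}
There are at most $e^{Cmn\log d}$ configurations. By Lemma~\ref{lem:univ} it suffices to bound the expected maximum of the left side by $\eps\ell/8$ in the Gaussian model.

Let $V=(v_1,v_1',\dots,v_m,v_m')$ have Gram matrix $\Gamma$, with diagonal $2\times2$ blocks $Q_1,\dots,Q_m$. The random part of~\eqref{eq:many} is $X(V)=\avg_j(\tilde H(v_j)+\tilde H(v'_j))$. Its variance is $\|\Gamma\|_F^2/(2nm^2)\le C/(nm)$. Group the configurations into classes according to $(x,x',Q_1,\dots,Q_m)$. There are at most $e^{Cn\log d}$ classes. By Gaussian concentration, maximizing over the class adds only $C\sqrt{\log d/m}\le C\ell^{5/2}$ to the expectation. So we fix a class.

Let $\Gamma_0$ be block diagonal with blocks $Q_j$, so that $\|\Gamma-\Gamma_0\|_F\le2$. Let $Y(V)=\avg_j(\ip{z_j}{v_j}+\ip{z'_j}{v'_j})$, where the pairs $(z_{j,i},z'_{j,i})\sim N(0,Q_j)$ are independent. Let $\hat V$ be another configuration in the class, with Gram matrix $\hat\Gamma$, and let $R$ be the matrix of inner products between $V$ and $\hat V$. Then
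\[
\E\big(X(V)-X(\hat V)\big)^2-\E\big(Y(V)-Y(\hat V)\big)^2
=\frac{\|\Gamma-\Gamma_0\|_F^2+\|\hat\Gamma-\Gamma_0\|_F^2-2\|R-\Gamma_0\|_F^2}{2nm^2}\le\frac4{nm^2}.
\]
Gaussian interpolation of a soft maximum, as in the quantitative Sudakov--Fernique inequality~\cite{Chat2}, lets us replace $X$ by $Y$ at a further cost of $C\sqrt{\log d/m}$.

After this replacement we maximize separately for each $j$. Write $Q=Q_j$. For a symmetric $2\times2$ matrix $M$, the quantity $\avg_i(v_i,v_i')M(v_i,v_i')^{\mathsf T}-\tr MQ$ vanishes on the class. We add half of it, and then maximize separately for each coordinate $i$. This leads to
\[
\max_{y\in\R^2}\Big(z^{\mathsf T}y-b_i(y_1)-b'_i(y_2)+\tfrac12y^{\mathsf T}My\Big),\qquad z\sim N(0,Q).
\]
Put $u_i=u(t,x_i)$ and $u_i'=u(t',x'_i)$. The convex conjugate of $b_i$ is $\Phi(t,h_i+z_1)-\Phi(t,h_i)-x_iz_1$. So for $M=0$ the maximum is $\frac12(u_iz_1^2+u'_iz_2^2)+O(\Lambda\|z\|^3)$. It is attained at a point $y^0=(u_iz_1,u'_iz_2)+O(\Lambda\|z\|^2)$ with $\|y^0\|\le\Lambda\|z\|$. The functions $b_i,b_i'$ are strongly convex with modulus $1/\Lambda$. So for $\|M\|_F\le1/(2\Lambda)$, the quadratic term raises the maximum by at most $\frac12(y^0)^{\mathsf T}My^0+\Lambda\|My^0\|^2$.

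Let $U$ be the Gram matrix of the vectors $(u_i)_i$ and $(u'_i)_i$. Take expectations and average over $i$. The terms $\frac12\bar u(x)Q_{11}+\frac12\bar u(x')Q_{22}$ cancel against those in $\cR+\cR'$. What remains is at most
\[
\frac12\sum_{k,l=1}^2M_{kl}Q_{kl}(U_{kl}-1)+\Lambda\ell\|M\|_F^2+\Lambda\ell^{3/2}.
\]
Choose $M_{kl}=-Q_{kl}(U_{kl}-1)/(\Lambda'\ell)$, where $\Lambda'$ is a large power of $\Lambda$. The first two terms then sum to at most $-(4\Lambda'\ell)^{-1}\sum_{k,l}Q_{kl}^2(U_{kl}-1)^2$. Every entry of $Q$ has absolute value at least $Q_{12}^2/(10\ell)$, and
\[
(U_{11}-1)+(U_{22}-1)-2(U_{12}-1)=\avg_i(u_i-u'_i)^2\ge\big(\bar u(x)-\bar u(x')\big)^2 .
\]
So the first two terms sum to at most $-g(v_j,v'_j)$, for a suitable exponent in the definition of $g$. The total error is $\eps^{-C}\ell^{3/2}\le\eps\ell/8$ when $C_0$ is large. This proves~\eqref{eq:many}.

\emph{Step 3: the projection.} Start with the projection $\Pi$ onto the span of $x,x'$. While some step satisfies
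\[
\cR(v)+\cR'(v')+g(v,v')>\eps\ell/4+\tfrac12m^2\big(|\Pi v|+|\Pi v'|\big),
\]
add $v$ and $v'$ to the range of $\Pi$. The left side is at most $1$ by Lemma~\ref{lem:basic}(a). So the new vectors have inner products at most $1/m$ with all earlier ones. By~\eqref{eq:many}, the process stops in fewer than $m$ rounds. The lemma now follows from~\eqref{eq:expand} and $|\ip xv|\le|\Pi v|$.
\end{proof}

\subsection{The ultrametric inequality. Proof of Proposition~\ref{prop:ultra}}

Let $T=\sqrt b$, and consider for $0\le s\le T+b$ the two $\cK$-valued martingales
\[
x_s=\E[A(G_T)\mid\cF_s],\qquad x'_s=\E[A(G_{T+b})\mid\cF_s].
\]
Put $\Delta_s=\ip{x_s-x'_s}{x'_s}$. By reversibility and the spectral theorem,
\begin{equation}\label{eq:ends}
\E\Delta_T=q(b)-q(2b),\qquad\E|\Delta_0|\le\|P_TA-P_{T+b}A\|\le b/T=\sqrt b .
\end{equation}
We will show that $\Delta$ cannot grow much. Throughout, $F=F_{G_0}$ is the potential of the initial graph, which is good.

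\emph{Step 1: cutting the paths into steps.} Let $\tau_0=0$. Let $\tau_{j+1}$ be the first time $s>\tau_j$ at which
\[
|x_s-x_{\tau_j}|^2+|x'_s-x'_{\tau_j}|^2\ge\ell\qquad\text{or}\qquad s\in\{T,T+b\}.
\]
Let $\nu$ be the index with $\tau_\nu=T+b$. We abbreviate $x_{\tau_j}$ to $x_j$, and similarly for $x'_j$ and $\Delta_j$. Put $t_j=|x_j|^2$, $t'_j=|x'_j|^2$, $v_j=x_{j+1}-x_j$ and $v'_j=x'_{j+1}-x'_j$. Each martingale has total variance at most one, so $\E\nu\le3/\ell$.

Let $\Xi_j,\Pi_j$ be given by Lemma~\ref{lem:step} at $(x_j,x_j')$, and put $\pi_j=|\Pi_jv_j|+|\Pi_jv'_j|$. Let $g_j=g(v_j,v_j')$ if step $j$ is short, and $g_j=0$ if it is long. A long step ends with a jump of $x$ or $x'$ of squared length greater than $\ell$. By Proposition~\ref{prop:chain}(b),(c) and Cauchy--Schwarz, for large $n$,
\begin{equation}\label{eq:errors}
\E\,\#\{\text{long steps}\}\le\frac{2\omega_1}{\ell^2}\le\eps^2,\qquad
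m^2\,\E\sum_{j<\nu}\pi_j\le\frac{Cm^2\sqrt{m\omega_1}}\ell\le\eps .
\end{equation}

\emph{Step 2: the total loss is small.} Let $Z_j=2(\Ps+\zeta)-F(x_j)-F(x'_j)$. By Lemma~\ref{lem:guerra}, $Z_j\ge0$. By Lemma~\ref{lem:step} and the boundedness of $F$,
\[
Z_{j+1}-Z_j\ge-\Xi_j(v_j,v'_j)+g_j-\Big(\eps\ell+m^2\pi_j+\frac C\eps\one_{\text{step $j$ is long}}\Big).
\]
The term $\Xi_j(v_j,v'_j)$ has conditional mean zero given $\cF_{\tau_j}$. The terms in parentheses have expected sum $O(\eps)$ by~\eqref{eq:errors}. Finally, \eqref{eq:FH}, \eqref{eq:success} and~\eqref{eq:couple} give $\E Z_\nu\le C(\eps+b^{1/4})$. Put $\beta=C(\eps+b^{1/4})$. Summing from $0$ to $\nu$, and from any stopping index $j_*\le\nu$ to $\nu$, we obtain
\begin{equation}\label{eq:budget}
\E\sum_{j<\nu}g_j\le\beta,\qquad\E Z_{j_*}\le\beta .
\end{equation}

\emph{Step 3: growth of $\Delta$ causes a loss.} We may assume that $\beta$ is smaller than any prescribed constant, since otherwise the proposition is trivial. Let $C_1$ be a large constant and let $\eta=\beta^{c_1}$, where the constant $c_1>0$ is chosen last. Let $j_*$ be the first index $j$ at which
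\begin{equation}\label{eq:stop}
\tau_j=T,\qquad\text{or}\qquad t_j\vee t'_j>1-\eta,\qquad\text{or}\qquad Z_j>\eta^{C_1}.
\end{equation}
Suppose that $j<j_*$ and $\Delta_j>\eta$. Then
\[
t_j-t_j'=|x_j-x'_j|^2+2\Delta_j\ge2\eta,
\]
so $\chi(t_j')-\chi(t_j)\ge c\eta^2$ by Lemma~\ref{lem:reg}(b). If $C_1$ is large, Lemma~\ref{lem:guerra} shows that $\bar u(x_j)$ and $\bar u(x_j')$ are within $\eta^3$ of $\chi(t_j)$ and $\chi(t'_j)$ respectively. Hence $|\bar u(x_j)-\bar u(x'_j)|\ge c\eta^2$. If step $j$ is short, the definition of $g$ now gives
\begin{equation}\label{eq:corr}
|\ip{v_j}{v'_j}|\le\eta^{-C}\ell^{3/4}g_j^{1/4}.
\end{equation}
For every $j$, the range of $\Pi_j$ contains $x_j$ and $x'_j$, so
\[
\Delta_{j+1}-\Delta_j=\ip{v_j}{x'_j}+\ip{v'_j}{x_j-2x'_j}+\ip{v_j}{v'_j}-|v'_j|^2\le3\pi_j+\ip{v_j}{v'_j}.
\]
Suppose that all steps are short. Sum this inequality from the last index $j\le j_*$ with $\Delta_j\le\eta$, or from $0$ if there is none. Using~\eqref{eq:corr} at all the indices with $\Delta_j>\eta$, we get
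\[
\Delta_{j_*}\le|\Delta_0|+\eta+9\ell+3\sum_{j<\nu}\pi_j+\eta^{-C}\sum_{j<\nu}\ell^{3/4}g_j^{1/4}.
\]
By H\"older's inequality and~\eqref{eq:budget}, the last sum has mean at most $(\ell\,\E\nu)^{3/4}\beta^{1/4}\le C\beta^{1/4}$. If some step is long we use $|\Delta|\le2$. With~\eqref{eq:ends} and~\eqref{eq:errors} this gives
\[
\E\Delta_{j_*}\le C\eta+\eta^{-C}\beta^{1/4}.
\]

\emph{Step 4: from $\tau_{j_*}$ to $T$.} By the martingale property,
\[
\E[\Delta_T\mid\cF_{\tau_{j_*}}]-\Delta_{j_*}\le\E\big[\ip{x_T-x_{j_*}}{x'_T-x'_{j_*}}\mid\cF_{\tau_{j_*}}\big]\le\sqrt{(1-t_{j_*})(1-t'_{j_*})}\;\one_{\tau_{j_*}<T}.
\]
In the three cases of~\eqref{eq:stop}, the right side is at most $0$, $\sqrt\eta$ and $1$. By~\eqref{eq:budget}, the third case has probability at most $\beta\eta^{-C_1}$. Altogether,
\[
q(b)-q(2b)=\E\Delta_T\le C\sqrt\eta+\eta^{-C}\beta^{1/4}.
\]
For small $c_1$ this is at most $C\beta^{c}$, which proves the proposition.\qed

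\section{Proofs of Corollaries \ref{cor:sep} and \ref{cor:local}}\label{sec:cor}

\begin{proof}[Proof of Corollary~\ref{cor:sep}]
For large $K'$ we have $d^{-a}\le(\log n)^{-K-1}$, so Theorem~\ref{thm:alg} solves the task.

In the $p$-biased Fourier basis, the sensitivity of a function $f$ is $\sum_S|S|\,|\hat f(S)|^2$, and clipping does not increase it. So the algorithms in (i) have sensitivity at most $n^{1-\delta/2}$. By Boppana's theorem~\cite{Boppana}, a bit computed by a circuit of size $s$ and depth $k$ has total influence $O(\log s)^{k-1}$ under the uniform measure. So the same bound holds in (ii) for large $n$. Apply Theorem~\ref{thm:hard} with $\delta/2$ in place of $\delta$ and $D=n^{1-\delta/2}$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:local}]
In a local algorithm of radius $R$, the output at a node is a function of its $R$-neighborhood, decorated with i.i.d.\ labels. Changing one pair affects only the nodes within distance $R$ of it, and their expected number is $O((2d)^R)$. Resampling a pair changes it with probability $2d/n$. So the sensitivity is $O((2d)^{R+1})$. We may assume $K\ge1/a$. Apply Theorem~\ref{thm:hard} with $\delta=1/2$ and $\log D=d^{1/K^2}/K$, for which $\eps=d^{-1/K}\ge d^{-a}$.
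\end{proof}

Finally we show that the exponent $1-\delta$ in Theorem~\ref{thm:hard} cannot be replaced by $1+\delta$, at least for bounds on the expected error. The argument adapts the use of Gibbs measures in~\cite{HSstrong}.

\begin{proposition}\label{prop:sharp}
For $d^{-a}\le\eps\le1$ there is an algorithm $A$ with $\Sens(A)\le n\eps^{-6}$ and $\E[\MC(G)-\cut_G(A(G))]\le C\eps n\sqrt d$.
\end{proposition}

\begin{proof}
Let $\varpi_G$ be the measure on bisections proportional to $\exp(nH_G/\eps)$. Let $\sigma(G)$ maximize $nH_G(\sigma)/\eps+\xi_\sigma$, where the seed $(\xi_\sigma)$ consists of i.i.d.\ Gumbel variables. Then $\sigma(G)$ has law $\varpi_G$, so its expected energy is within $\eps$ of the best bisection. Given $G$ and $G'$, the probability that $\sigma(G)\ne\sigma(G')$ is at most twice the total variation distance between $\varpi_G$ and $\varpi_{G'}$.

Let $s=\eps^6/n$, and condition on a graph $G$ satisfying~\eqref{eq:edges} and Lemma~\ref{lem:basic}(a). For each $\sigma$, the variable $n(H_{G^s}-H_G)(\sigma)/\eps$ is a sum of independent terms bounded by one. Its mean and its variance are $O(sn/\eps^2)=O(\eps^4)$. By Jensen's inequality, the relative entropy of $\varpi_G$ with respect to $\varpi_{G^s}$ has mean $O(\eps^4)$. Pinsker's inequality gives $\E|\sigma(G)-\sigma(G^s)|^2\le C\eps^2$.

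Put $A(G)=\E[\sigma(G^s)\mid G,\xi]$. By the Fourier expansion $\Sens(A)\le1/s$. Also $|\ip{A(G)}\one|\le1/n$ and $\E|A(G)-\sigma(G)|\le C\eps$. Conclude with Lemma~\ref{lem:basic}(a), \eqref{eq:cut} and Theorem~\ref{thm:alg}.
\end{proof}

\section{Conclusions and further questions}

For Max-Cut on random graphs, accuracy $\eps$ is available in polynomial time but requires sensitivity exponential in a power of $1/\eps$, up to the nearly linear scale. Several steps of our proof lose polynomial factors, and we have not tried to find the correct power.

\begin{OpenProblem}
Let $\eps(D)$ be the best accuracy attainable on $\G(n,1/2)$ with sensitivity $D$, in the limit $n\to\infty$. Determine the rate at which $\eps(D)$ decays.
\end{OpenProblem}

The advantage of polynomial time in Corollary~\ref{cor:sep} is a $1/\mathrm{polylog}(n)$ fraction of the surplus. For Max-Cut on $\G(n,1/2)$ one should not expect a constant fraction, in view of~\cite{Montanari}. Other models may behave differently.

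\begin{OpenProblem}
Is there a mean field spin glass on which a polynomial time algorithm beats all algorithms of sensitivity $n^{1-\delta}$ by a constant in the energy per spin?
\end{OpenProblem}

\end{document}
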